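\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bb}{\mathbf b}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cre}{\mathsf c}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}
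\title{Families of gapped spin chains with fusion category symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify continuous families of gapped quantum spin chains with an arbitrary unitary fusion category symmetry. For translation invariant, exponentially decaying interactions, we show that a family is determined up to stable homotopy by a module category and a non-abelian \v Cech class with coefficients in its 2-group of autoequivalences, and that every class occurs. This proves, for such chains, the one-dimensional conjecture of Inamura and Ohyama. No matrix product form is assumed. As applications, we classify non-abelian Thouless pumps and find the exact obstruction to realizing a given monodromy.
\end{abstract}

\maketitle

\section{Introduction}

The finite symmetries of a quantum spin chain need not form a group. In general they form a unitary fusion category $\cC$, and the local operators commuting with them form a \emph{fusion spin chain} \cite{J}. This assigns to an interval of $n$ sites the algebra $\End(X^{\otimes n})$, where $X$ is an object in a category $\cD$ of charges which is Morita equivalent to $\cC$. An on-site action of a finite group $G$ corresponds to $\cD=\Rep(G)$, and anyon chains give examples for every $\cD$. Gapped phases with symmetry $\cC$ are labelled in the physics literature by indecomposable module categories $\cM$ \cite{TW}. See \cite{GLM} for matrix product states, and \cite{MYL,Lan} for operator algebraic approaches.

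Phases are only the components of the space of gapped systems. Loops in this space are Thouless pumps, and three-parameter families carry a higher Berry class \cite{KS}. Without symmetry, Kitaev predicted that the space is a $K(\Z,3)$. Spiegel et al.\ \cite{S+} proved that translation invariant injective matrix product states form a $K(\Z,2)\times K(\Z,3)$, the extra factor being the Chern number per site. Invariants for such families with a group symmetry appear in \cite{GSSV}. For invertible states, pumps were classified in \cite{BDFJ}, and Kubota constructed Kitaev's spectrum and computed its homotopy groups in one dimension \cite{Ku}. De Roeck, Fraas and Carvalho showed that gapped ground states of ordinary chains are short-range entangled \cite{DFC}.

For non-invertible symmetries there is no stacking operation, and the topology depends on the phase. Let $\cG_\cM$ be the 2-group of module autoequivalences of $\cM$. Inamura and Ohyama \cite{IO} constructed invariants for loops of symmetric injective matrix product states. They conjectured that for \emph{every} phase $\cM$, families of gapped systems over a space $T$ are classified by the non-abelian \v Cech cohomology $\check H^1(T,\cG_\cM)$. Pumps were studied further in \cite{LDM}. The purpose of this paper is to prove the conjecture in the following form.

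\begin{thm}\label{main}
Let $\cD$ be a unitary fusion category and $T$ a finite connected simplicial complex. There is a bijection, natural in $T$,
\[
\{\text{gapped families over }T\}/\text{stable equivalence}\ \cong\ \coprod_{[\cM]}\check H^1(T,\cG_\cM),
\]
where $[\cM]$ runs over the equivalence classes of indecomposable $\cD$-module categories.
\end{thm}

Morita equivalent fusion categories have equivalent 2-categories of module categories \cite[Section 7.12]{EGNO}, so the right side can equally be computed from $\cC$.

The conjecture is a physical statement, and a theorem requires a choice of model. Ours is given in Definitions \ref{gapped} and \ref{stable}. We take translation invariant states which are uniformly gapped ground states of exponentially decaying symmetric interactions. We allow homotopies, blocking of sites, and enlargement of the site object. The last two operations remove the charge and the Chern number per site, which are artifacts of translation invariance. The states need not be matrix product states or frustration free, and the symmetry may be anomalous or spontaneously broken. We do not treat chains without translation invariance, or the higher dimensional conjectures of \cite{IO}.

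The basic idea is to study a half-chain together with its inductive limit action of $\cD$ \cite{CHJ,EJ}. We show that in a gapped state its weak closure is the Hilbert completion of a module category $\cM$. This is a categorical form of the split property used by Matsui and Ogata \cite{Ma,Og}. In a family, the weak closures form a locally trivial bundle, and its transition data is the \v Cech class. It generalizes the gerbe of a family of matrix product states \cite{OR}. Truncating the half-chain density operators gives a family of valence bond states, with varying bond objects, which approximates the given family after blocking. We then deform one family into the other.

In Section \ref{sec:examples} we obtain the following consequences. Here $\Gamma_\cM$ is the finite group of isomorphism classes of objects of $\cG_\cM$.
\begin{enumerate}
\item Pumps in the phase $\cM$ are classified by conjugacy classes in $\Gamma_\cM$.
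\item Over a simply connected space $T$, families in any phase are classified by $H^3(T,\Z)$.
\item A principal $\Gamma_\cM$-bundle is the monodromy of a gapped family if and only if a characteristic class in $H^4(T,\Z)$ vanishes.
\end{enumerate}

\section{Gapped states on fusion spin chains}

Throughout, $\cD$ is a strict unitary fusion category, and module categories are unitary and finitely semisimple. We write tensor products of objects by juxtaposition. A \emph{site object} is an object $X\in\cD$ containing every simple object, and $d$ denotes its dimension. For a finite interval $I\subset\Z$ set $A_I=\End(X^{|I|})$, with inclusions given by tensoring with identities. The inductive limit is a C*-algebra $A$ with a shift automorphism $\tau$. We write $I^{+\ell}$ for $I$ enlarged by $\ell$ sites at both ends. On a direct sum of type I factors, $\Tr$ is the trace with value $1$ on minimal projections, and densities are taken with respect to $\Tr$.

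For $\mu>0$, let $A^\mu\subset A$ be the Banach space with norm
\[
\|x\|_\mu=\inf\Big\{\sum_Ie^{\mu|I|}\|x_I\|\ :\ x=\sum_Ix_I,\ x_I\in A_I\Big\}.
\]
By the Bartle--Graves theorem, the decomposition can be chosen continuously in $x$. We regard $x$ as the density of the Hamiltonian $\sum_j\tau^j(x)$, and put $\delta_x(y)=\sum_j[\tau^j(x),y]$. At most $|I|+|J|$ translates of $I$ meet $J$, so
\begin{equation}\label{cauchy}
\|\delta_x(y)\|_{\mu-\sigma}\le\sigma^{-1}\|x\|_\mu\|y\|_\mu\qquad(0<\sigma<\mu).
\end{equation}

\begin{defn}\label{gapped}
A \emph{gapped family} over $T$ consists of a site object and a weak* continuous family $(\omega_t)_{t\in T}$ of $\tau$-invariant states on $A$ with the following property. There are $\mu,\Delta>0$ and a continuous family of self-adjoint $x_t\in A^\mu$ such that, for all local $a$,
\begin{equation}\label{gap}
\omega_t(a^*\delta_{x_t}(a))\ge\Delta\big(\omega_t(a^*a)-|\omega_t(a)|^2\big).
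\end{equation}
\end{defn}

\begin{rem}
Condition \eqref{gap} says that the GNS Hamiltonian has a one-dimensional kernel, and that the rest of its spectrum lies in $[\Delta,\infty)$. Any gapped ground state of a symmetric Hamiltonian satisfies it after restriction to the symmetric operators. The admissible families $x_t$ for given states form a convex set, so including them in the data would not change the classification.
\end{rem}

\begin{defn}\label{stable}
\emph{Stable equivalence} is the equivalence relation generated by three operations.
\begin{enumerate}
\item \emph{Homotopy}: the two ends of a gapped family over $T\times[0,1]$ are equivalent.
\item \emph{Blocking}: keep the states and replace $X$ by $X^N$.
\item \emph{Embedding}: given isometries $\iota_t:X\to X'$, defined up to phase and admitting continuous local representatives, pass to the states $\omega_t'(a)=\omega_t((\iota_t^{\otimes I})^*a\,\iota_t^{\otimes I})$, $a\in\End(X'^{|I|})$.
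\end{enumerate}
\end{defn}

Embeddings include adding unoccupied states at each site, and stacking with a family of product states on which the symmetry acts trivially.

\begin{lem}
Blocking and embedding take gapped families to gapped families.
\end{lem}

\begin{proof}
For blocking, use $\sum_{j=0}^{N-1}\tau^j(x)$. For an embedding, write $x=\sum x_I$ with self-adjoint terms and put
\[
x'=\sum_I\iota^{\otimes I}x_I(\iota^{\otimes I})^*+\Lambda(1-\iota\iota^*),\qquad \Lambda\ge\Delta+\sup_t\sum_I|I|\,\|x_I\|.
\]
Since $X$ contains all simple objects, there are $\iota_0=\iota,\iota_1,\dots,\iota_k:X\to X'$ with $\sum\iota_i\iota_i^*=1$. For $a\in\End(X'^{|J|})$ and a multi-index $\mathbf i$ on $J$, let $a_{\mathbf i}=\iota_{\mathbf i}^*a\,\iota^{\otimes J}\in A_J$. Let $Z_{\mathbf i}$ be the set of sites with nonzero index, and $y_{\mathbf i}$ the sum of the terms $\tau^j(x_I)$ whose intervals meet $Z_{\mathbf i}$. Then
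\[
\omega'(a^*\delta_{x'}(a))=\sum_{\mathbf i}\omega(a_{\mathbf i}^*\delta_x(a_{\mathbf i}))+\sum_{\mathbf i\ne0}\omega\big(a_{\mathbf i}^*(\Lambda|Z_{\mathbf i}|-y_{\mathbf i})a_{\mathbf i}\big).
\]
In the second sum $\Lambda|Z_{\mathbf i}|-y_{\mathbf i}\ge\Delta$. Since $\omega'(a)=\omega(a_0)$ and $\omega'(a^*a)=\sum\omega(a_{\mathbf i}^*a_{\mathbf i})$, we obtain \eqref{gap}.
\end{proof}

The \emph{half-chain category} $\cA$ is the C*-category with the objects of $\cD$ and morphism spaces
\[
\cA(Y,Z)=\varinjlim_n\Hom(YX^n,ZX^n),
\]
where the connecting maps are $f\mapsto f\otimes1_X$. It contains $\cD$, and $\cD$ acts on it by left tensoring. We identify $\cA(1,1)$ with the algebra $A_{\ge1}$ of the sites $1,2,\dots$. This is the categorical form of a stationary AF-action, as in \cite{CHJ} and \cite[Section 2.2]{EJ}. An \emph{automorphism} of $\cA$ is required to fix the objects and morphisms of $\cD$ and to commute with left tensoring.

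\subsection{Consequences of the gap}

Fix a gapped family. In this subsection $C,c>0$ denote constants which depend only on the family, and in particular not on $t$. We suppress $t$ when possible. Let $\Omega$ be the GNS vector, and let $\rho_J\in A_J$ be the density of $\omega|_{A_J}$. We begin with the clustering argument of Hastings and Koma \cite{HK}, applied to the full commutant of an interval.

\begin{lem}\label{cluster}
Let $a\in A_I$ and $J=I^{+\ell}$. If an operator $y$ on the GNS space commutes with $A_J$, then $|\langle\Omega,y(a-\omega(a))\Omega\rangle|\le Ce^{-c\ell}\|a\|\|y\|$. Consequently
\begin{equation}\label{C}
\Tr\big|\rho_J^{1/2}(a-\omega(a))\rho_J^{1/2}\big|\le Ce^{-c\ell}\|a\|.
\end{equation}
\end{lem}

\begin{proof}
Let $\alpha_s$ be the dynamics, and $\alpha^J_s$ the dynamics of the terms contained in $J$. The Lieb--Robinson bound \cite[Theorem 3.4]{NSY} gives a constant $v$ with
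\[
\|\alpha_s(a)-\alpha_s^J(a)\|\le C|s|e^{v|s|-c\ell}\|a\|.
\]
The constants do not depend on $|I|$, since $I$ enters only through a sum of an exponentially decaying function over $I\times J^c$. The bound is stated for ordinary spin chains. To apply it, take the site space $\bigoplus\Hom(Y',YX)$, summed over simple $Y,Y'$. Let $A_I$ act on strings with matching labels in the usual way, and by zero on the others. The matching strings over a larger interval form an invariant subspace, on which the algebra of that interval acts faithfully.

Assume $\omega(a)=0$ and $\|a\|,\|y\|\le1$, and set $F(s)=\langle\Omega,[y,\alpha_s(a)]\Omega\rangle$. We have $\mathrm{p.v.}\int e^{-s^2/\ell}e^{isE}\frac{ds}{i\pi s}=\operatorname{erf}(E\sqrt\ell/2)$. The spectral theorem and the gap therefore give
\[
\int e^{-s^2/\ell}F(s)\frac{ds}{i\pi s}=2\langle\Omega,ya\Omega\rangle+O(e^{-\Delta^2\ell/4}).
\]
For $|s|\le c\ell/2v$ we use $|F(s)|\le2C|s|e^{-c\ell/2}$, and elsewhere $|F(s)|\le2$. This proves the first claim. For the second, identify $A_J\Omega$ with $A_J\rho_J^{1/2}$. Let $y$ act on this subspace by right multiplication by a contraction supported on $\supp\rho_J$, and by zero on its complement.
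\end{proof}

Next we prove an area law. The use of a scale at which mutual information is small follows Hastings \cite{Ha} and Brand\~ao--Horodecki \cite{BH}.

\begin{lem}\label{area}
There is $\lambda>0$ with $\|\rho_J\|\ge\lambda$ for all $J$ and $t$. Moreover, for all $J$ and $\ell$, the eigenvalues of $\rho_J$ after the largest $Cd^{2\ell}$ have sum at most $Ce^{-c\ell}$.
\end{lem}

\begin{proof}
An interval of length $n$ acts on $H_n=\bigoplus_Y\Hom(Y,X^n)$, summed over simple $Y$, and $\dim H_n\le d^n$. Let $S_n$ be the entropy of its density and $\lambda_n$ the largest eigenvalue. Let $|I|=n$ and $J=I^{+\ell}$. Decomposing $X^\ell$, $X^n$, $X^\ell$ into simple objects gives an isometry
\[
H_{n+2\ell}\to H_n\otimes B,\qquad B=H_\ell\otimes H_\ell\otimes\bigoplus\Hom(Y,Y_1Y_2Y_3).
\]
The last factor has a fixed dimension $e^z$. The marginals of $\rho_J$ on $H_n$ and on the two copies of $H_\ell$ are the densities of the three subintervals. The same construction with two subintervals gives $S_{m+n}\le S_m+S_n+z$, so $s=\lim S_n/n$ exists. By subadditivity and the Araki--Lieb inequality, the mutual information $\mathcal I$ between $H_n$ and $B$ satisfies
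\begin{equation}\label{mi}
\mathcal I\le S_n+2S_\ell+z-S_{n+2\ell},\qquad\mathcal I\le4S_\ell+2z.
\end{equation}

Let $\Psi\in H_n\otimes B\otimes E$ purify $\rho_J$, with $E$ sufficiently large. Write $\varepsilon_\ell=Ce^{-c\ell}$. By \eqref{C}, contractions in $A_I$ and on $E$ have covariance at most $\varepsilon_\ell$ in $\Psi$. The squared fidelity is at least the exponential of minus the relative entropy. So by Uhlmann's theorem, the product $\rho_I\otimes\rho_B$ of the marginals has a purification $\Psi'$ with $|\langle\Psi,\Psi'\rangle|^2\ge e^{-\mathcal I}$.

Let $P_i\in A_I$ be minimal projections diagonalizing $\rho_I$. The vectors $P_i\Psi'$ have mutually orthogonal supports $Q_i$ in $E$, and $\sum P_i\otimes Q_i$ is a projection fixing $\Psi'$. Apply the covariance bound to $\sum\pm P_i$ and $\sum\pm Q_i$, with the same signs in both sums, and average over the signs. This gives
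\begin{equation}\label{top}
e^{-\mathcal I}\le\sum_i\langle P_i\otimes Q_i\rangle_\Psi\le\sum_i\langle P_i\rangle_\Psi\langle Q_i\rangle_\Psi+\varepsilon_\ell\le\lambda_n+\varepsilon_\ell.
\end{equation}
Suppose $P_1$ belongs to $\lambda_n$. The marginal of $P_1\Psi$ on $E$ has rank at most $\dim B$. It lies within trace distance $\varepsilon_\ell$ of $\lambda_n$ times the marginal of $\Psi$, which has the same nonzero eigenvalues as $\rho_J$. Hence
\begin{equation}\label{tail}
\text{the eigenvalues of $\rho_J$ after the largest $e^zd^{2\ell}$ have sum at most $\varepsilon_\ell/\lambda_n$.}
\end{equation}

Fix $t$. Since $S_\ell-s\ell=o(\ell)$, we can choose $\ell$ with $\exp(-2(S_\ell-s\ell)-z-1)\ge2\varepsilon_\ell$. For infinitely many $n$ we have $S_{n+2\ell}-S_n\ge2s\ell-1$. For these $n$, \eqref{mi} and \eqref{top} bound $\lambda_n$ away from zero. Applying \eqref{tail} with $\lfloor\sqrt n\rfloor$ in place of $\ell$ gives $S_{n+2\lfloor\sqrt n\rfloor}=O(\sqrt n)$ along this sequence. Thus $s=0$.

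We can now choose $\ell$ with $\exp(-4S_\ell-2z)>2\varepsilon_\ell$. This inequality persists near $t$, and gives $\lambda_n\ge\varepsilon_\ell$ for every $n$. Compactness of $T$ yields $\lambda$. The second claim follows from \eqref{tail} when $|J|>2\ell$, and is trivial otherwise.
\end{proof}

The next lemma corrects a Hamiltonian term with small expectation to one with zero expectation. Its first step is a form of the local indistinguishability condition of \cite{BHM}.

\begin{lem}\label{correct}
There are numbers $\kappa_N\to0$ with the following property. Block $N$ sites, and let $0\le h_t\le1$ be a continuous family of operators on two adjacent blocks, defined on a subset of $T$. Then there is a continuous family of positive $\tilde h_t$ in the space $A^2$ of the blocked chain with
\[
\omega_t(\tilde h_t)=0,\qquad\|\tilde h_t-h_t\|_2\le2e^{12}\omega_t(h_t)^{1/2}+\kappa_N.
\]
\end{lem}

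\begin{proof}
First we work in the original chain. Let $g:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $J=I^{+\ell}$ put $P=g(e^{c\ell/2}\rho_J)$, with $c$ as in \eqref{C}. It depends continuously on $t$. By \eqref{C}, $\|P(a-\omega(a))P\|\le Ce^{-c\ell/2}\|a\|$ for $a\in A_I$. Lemma \ref{area}, applied with a small multiple of $\ell$, shows that $\omega(1-P)$ is exponentially small in $\ell$. Hence, for a new exponentially decaying sequence $\varepsilon_\ell$,
\begin{equation}\label{ltqo}
\|(1-P)\Omega\|\le\varepsilon_\ell,\qquad\|aP\|\le\|a\Omega\|+\varepsilon_\ell\|a\|\quad(a\in A_I).
\end{equation}

Let $I_0$ be the union of the two blocks. Put $\ell_n=2^nN$ and $I_n=I_{n-1}^{+\ell_n}$, so that $I_n$ consists of $2^{n+2}-2$ blocks. Let $P_n$ be the operator above for $I_{n-1}\subset I_n$, and define the contractions
\[
y_n=h^{1/2}(1-P_1)\cdots(1-P_n)\in A_{I_n}.
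\]
Then $\|y_0\Omega\|=\omega(h)^{1/2}$, and $\|y_n\Omega\|\le\varepsilon_{\ell_n}$ for $n\ge1$. By \eqref{ltqo},
\[
\|y_{n+1}^*y_{n+1}-y_n^*y_n\|\le2\|y_nP_{n+1}\|\le2\|y_n\Omega\|+2\varepsilon_{\ell_{n+1}}.
\]
In the norm $\|\cdot\|_2$ of the blocked chain, this difference has weight $\exp(2^{n+4}-4)$, whereas $\varepsilon_{\ell_n}\le C\exp(-c2^nN)$. So for large $N$ the limit $\tilde h=\lim y_n^*y_n$ exists in $A^2$, uniformly in $t$, and has the stated properties. For the finitely many remaining $N$, take $\tilde h=0$ and $\kappa_N=e^4$.
\end{proof}

\subsection{Valence bond states and their perturbations}

Let $\cM$ be an indecomposable left $\cD$-module category. We regard $\cD$, $\cM$, $\cM^{op}$ and the dual category $\cD'$ as the four components of a unitary multifusion category. Thus for $b\in\cM$ we have $b\bar b\in\cD$ and $\bar bb\in\cD'$. Right tensoring identifies $\cD'$ and $\cM^{op}$ with the categories of module functors $\cM\to\cM$ and $\cM\to\cD$ \cite[Chapter 7]{EGNO}. We identify $\End(b)$ with $\Hom(1,\bar bb)$ by $y\mapsto|y\rangle=(1\otimes y)|1\rangle$, where the duality $|1\rangle$ is normalized by $\langle y|y'\rangle=\Tr(y^*y')$. Conjugate morphisms satisfy $(\bar y\otimes1)|y'\rangle=|y'y^*\rangle$.

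The following is a categorical version of the simplest states in \cite{FNW}.

\begin{cons}\label{vb} \textbf{Valence bond states.}
Let $b\in\cM$, let $W:b\bar b\to X$ be an isometry, and let $r\in\End(b)$ be positive with $\Tr r^2=1$. Put $\eta=|r\rangle$. Let $\cK$ be the inductive limit of the Hilbert spaces $\cK(I)=\Hom(1,\bar bX^{|I|}b)$, where we add sites on the right and left using the isometries
\[
V=(W\otimes1)(1\otimes\eta):b\to Xb,\qquad(1\otimes W)(\eta\otimes1):\bar b\to\bar bX.
\]
We allow the empty interval between two sites, and let $\Omega$ be the image of $\eta$. The algebra $A$ acts on $\cK$, and $\Omega$ defines a $\tau$-invariant state $\varphi$. For $0\le f\le1$ in $\End(b)$ with $fr=r$, define
\begin{equation}\label{parent}
h=1-(W\otimes W)(f\otimes\eta\eta^*\otimes\bar f)(W\otimes W)^*\in A_{[0,1]}.
\end{equation}
Let $p$ be the projection $1-h$ obtained for $f=1$, and put $p_j=\tau^j(p)$. The $p_j$ commute with each other and with $h$, and we have $h\ge1-p$ and $h\Omega=0$.
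\end{cons}

We need two properties of this model. First, for $L=[i,j]$ with $i<j$, and $\xi\in\cK([i+1,j-1])$, put
\[
\cre_L(\xi)=(W\otimes1\otimes W)(1_b\otimes\xi\Omega^*\otimes1_{\bar b})(W\otimes1\otimes W)^*\in A_L.
\]
Then $\cre_L(\xi)\Omega=\xi$, $\cre_L(\xi)^*\Omega=\langle\xi,\Omega\rangle\Omega$ and $\|\cre_L(\xi)\|=\|\xi\|$. In particular $\cK$ is the GNS space. Let $\Pi_I$ be the product of the $|I|+1$ projections $p_j$ whose bonds $[j,j+1]$ meet $I$. It equals $\cre_{I^{+1}}(\Omega)$, so
\begin{equation}\label{exact}
\Pi_Ia\Pi_I=\varphi(a)\Pi_I\qquad(a\in A_I).
\end{equation}

Second, call the bond $[j,j+1]$ \emph{excited} in a vector annihilated by $p_j$. Then $\Omega^\perp=\bigoplus_L\cK_L$, where $\cK_L$ is spanned by the joint eigenvectors whose excited bonds have convex hull $L$. We have $\cK_{[i,j]}\subset\cK([i+1,j-1])$, and $A_I\Omega$ has components only for $L\subset I^{+1}$. We write $\cre(\xi)=\sum_L\cre_L(\xi_L)$ when $\sum\|\xi_L\|<\infty$. The operator $H_0=\sum_j\tau^j(h)$ is at least $1$ on $\Omega^\perp$, so $\varphi$ satisfies \eqref{gap} for $h$ with $\Delta=1$.

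We now perturb $h$. The proof is a Newton iteration of the kind used for ordinary spin systems in \cite{BHM,DS}. We will need that the threshold does not depend on the site object.

\begin{prop}\label{kam}
There is a universal $\epsilon_*>0$ with the following property. For any data as in Construction \ref{vb} and any self-adjoint $v\in A^2$ with $\|v\|_2\le\epsilon_*$, there is an automorphism $\beta$ of $A$, commuting with $\tau$, such that:
\begin{enumerate}
\item $\varphi\circ\beta$ is the unique $\tau$-invariant state minimizing the expectation of $h+v$, and it satisfies \eqref{gap} for $h+v$ with $\Delta=1/2$.
\item There are a unitary $w\in A$ and an automorphism $\beta^+$ of $\cA$ with $\beta=\Ad w\circ\beta^+$ on $A_{\ge1}$. For fixed data, $w$ is norm continuous and $\beta^+$ is point-norm continuous in $v$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof $C$ is universal, $0<\sigma<1$, and all exponents lie in $[1,2]$. For self-adjoint $F$ put
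\[
[F]_\mu=\inf\sum_J(|J|+1)e^{\mu(|J|+2)}\|F_J\|,
\]
where the infimum is over decompositions $F=\sum F_J$ with $F_J=F_J^*\in A_J$ and $F_J\Omega=0$. By \eqref{exact}, such terms satisfy $F_J=(1-\Pi_J)F_J(1-\Pi_J)$. Also $1-\Pi_J$ is dominated by a sum of $|J|+1$ translates of $h$. Suppose $[F]_\mu\le1/2$. Then $H=\sum_j\tau^j(h+F)$ satisfies
\begin{equation}\label{relative}
\tfrac12H_0\le H\le\tfrac32H_0\ \text{ as forms},\qquad\psi(h+F)\ge\tfrac12\psi(h)\ \text{ for invariant states }\psi.
\end{equation}

\emph{Step 1: the linear equation.} Let $v=v^*\in A^\mu$ and $\xi=H^{-1}(v-\varphi(v))\Omega$. We claim that
\begin{equation}\label{linear}
\sum_Le^{(\mu-\sigma)|L|}\|\xi_L\|\le C\sigma^{-1}\|v\|_\mu.
\end{equation}
By linearity it suffices to treat $v\in A_I$, with $e^{\mu|I|}\|v\|$ in place of $\|v\|_\mu$. Write $L\vee I$ for the convex hull of $L\cup I$. Let $D$ act on $\cK_L$ by the scalar $\min(n,e^{\mu|L\vee I|})$. It commutes with $H_0$.

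A term $F_J$ does not change the excitations on bonds disjoint from $J$. Fix those excitations, and require at least one excited bond meeting $J$. Then $|L\vee I|$ can vary by at most $|J|+2$. Hence $\|DF_JD^{-1}\|\le e^{\mu(|J|+2)}\|F_J\|$, and this operator is still supported under $1-\Pi_J$. The same holds for all translates. Therefore $D(H-H_0)D^{-1}$ is bounded in absolute value by $H_0/2$ as a form. Pairing the equation for $\xi$ with $D^2\xi$ gives
\[
\|D\xi\|\le2\|D(v-\varphi(v))\Omega\|\le2e^{\mu(|I|+2)}\|v\|.
\]
Let $n\to\infty$. At most $4m^2$ intervals $L$ have $|L\vee I|\le m$, so $\sum_Le^{-2\sigma|L\vee I|}\le C\sigma^{-2}$. The Cauchy--Schwarz inequality gives \eqref{linear}.

Put $S=\cre(\xi)-\cre(\xi)^*$ and $F'=v-\varphi(v)-\delta_{h+F}(S)$. Then $\|S\|_{\mu-\sigma}\le C\sigma^{-1}\|v\|_\mu$. The element $F'$ is self-adjoint, $F'\Omega=0$, and $\|F'\|_{\mu-2\sigma}\le C\sigma^{-2}\|v\|_\mu$ by \eqref{cauchy}. For self-adjoint $y\in A_I$, set $\zeta=(y-\varphi(y))\Omega$ and
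\[
\Theta(y)=y-\varphi(y)-\cre(\zeta)-\cre(\zeta)^*\in A_{I^{+1}}.
\]
Then $\Theta(y)\Omega=0$ and $\|\Theta(y)\|\le C|I|\|y\|$. If $F'=\sum y_I$, then $F'=\sum\Theta(y_I)$ because $F'\Omega=0$. Thus
\begin{equation}\label{newF}
[F']_{\mu-3\sigma}\le C\sigma^{-4}\|v\|_\mu.
\end{equation}

\emph{Step 2: iteration.} By \eqref{cauchy}, the map $\delta_S^n:A^{\mu-\sigma}\to A^{\mu-2\sigma}$ has norm at most $(n\sigma^{-1}\|S\|_{\mu-\sigma})^n$. If $\sigma^{-2}\|v\|_\mu$ is small, then $\alpha=\exp\delta_S$ converges between these spaces, and differs from the inclusion by at most $C\sigma^{-2}\|v\|_\mu$. It is the pointwise limit of $\Ad\exp\sum_{|j|\le n}\tau^j(S)$, and extends to an automorphism of $A$ commuting with $\tau$.

Write $\equiv$ for equality modulo the closed span of $1$ and the range of $1-\tau$, in the relevant space $A^{\mu'}$. This relation is preserved by $\alpha$. Equivalent elements have the same derivation, and their expectations in invariant states differ by a constant. We have $\delta_x(y)\equiv-\delta_y(x)$. It follows that
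\[
\alpha(h+F+v)\equiv h+(F+F')+v',\qquad v'=\delta_S(v)+\sum_{n\ge2}\frac{\delta_S^n(h+F+v)}{n!},
\]
where $\|v'\|_{\mu-3\sigma}\le C\sigma^{-4}\|v\|_\mu^2$.

Iterate this step, starting from $F_0=0$, $v_0=v$, $\mu_0=2$, with $\sigma_k=2^{-k}/6$ and $\mu_{k+1}=\mu_k-3\sigma_k$. Then $\mu_k\downarrow1$. If $\epsilon_*$ is small, induction and \eqref{newF} give $\|v_k\|_{\mu_k}\le32^{-k}\epsilon_*$ and $[F_k]_{\mu_k}\le1/2$. The products $\beta_k=\alpha_k\cdots\alpha_0$ converge as maps $A^2\to A^1$. Their inverses converge pointwise, since $\sum_k\|\alpha_k^{-1}(a)-a\|<\infty$ for local $a$. So the limit $\beta$ is an automorphism, and $\beta(h+v)\equiv h+F_\infty$ with $[F_\infty]_1\le1/2$.

By \eqref{relative}, $\varphi$ has gap $1/2$ for $h+F_\infty$, and any minimizing invariant state vanishes on $h$. By \eqref{exact} such a state equals $\varphi$. The gap inequality extends to $a\in A^1$ by continuity, so we can transport it by $\beta$. This proves (1).

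\emph{Step 3: cutting the chain.} Write $S=\sum S_L$ with $S_L=\cre_L(\xi_L)-\cre_L(\xi_L)^*$. Define $\alpha^+$ and $\alpha^-$ like $\alpha$, keeping only the translates of the $S_L$ in $[1,\infty)$ and $(-\infty,0]$ respectively. The omitted terms have total norm at most $\sum|L|\|S_L\|$. The Dyson series gives $\alpha=\alpha^+\alpha^-\Ad u$, with $u\in A$ unitary and $\|u-1\|\le\sum|L|\|S_L\|$.

These bounds are summable along the iteration. Hence $\beta_k=\beta_k^+\beta_k^-\Ad u_k$, where $\beta_k^\pm=\alpha_k^\pm\cdots\alpha_0^\pm$ and $(u_k)$ is norm Cauchy. The $\beta_k^\pm$ and their inverses converge by the estimates of Step 2. Those estimates also apply to $\cA(Y,Y)$, which is a half-chain with one extra site $Y$ on the left. Taking corners of $\cA(Y\oplus Z,Y\oplus Z)$, we obtain an automorphism $\beta^+$ of $\cA$. Set $w=\beta^+\beta^-(\lim u_k)$.

Finally, $\xi$ depends continuously on $(F,v)$ in the norm on the left of \eqref{linear}. This follows from the resolvent identity and dominated convergence, using the bound on $\|D\xi\|$. So every step is continuous in $v$, and all the limits are uniform. This proves (2).
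\end{proof}

\section{The half-chain invariant}

Let $\Hilb(\cM)$ be the category of sums $\bigoplus_m m\otimes K_m$, where $m$ runs over the simple objects of $\cM$ and the $K_m$ are separable Hilbert spaces. Operator topologies and compactness refer to the spaces $K_m$. Let $\Gamma=\Gamma_\cM$ be the group of isomorphism classes of invertible objects of $\cD'$, for which we fix representatives. These objects and their unitary isomorphisms form the 2-group $\cG_\cM$.

\subsection{Realizations}

\begin{defn}
A \emph{realization} of a $\tau$-invariant state $\omega$ consists of an indecomposable module category $\cM$, an object $\bb\in\Hilb(\cM)$, a $*$-functor given by maps $\pi:\cA(Y,Z)\to\Hom(Y\bb,Z\bb)$, and a density $\rho\in\End(\bb)$. We require that:
\begin{enumerate}
\item $\pi(f)=f\otimes1_\bb$ for $f$ in $\cD$, and $\pi(1_Y\otimes f)=1_Y\otimes\pi(f)$ for $f$ in $\cA$;
\item all the maps $\pi$ have weakly dense range;
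\item $\omega(a)=\Tr(\rho\,\pi(a))$ for $a\in A_{\ge1}$.
\end{enumerate}
A \emph{continuous realization} of a family has $\cM$ and $\bb$ fixed, $\pi_t(f)$ strongly continuous for each $f$, and $\rho_t$ continuous in trace norm. A family is \emph{regular} if it has a continuous realization near every point.
\end{defn}

Every object of $\cM$ is a summand of some $Y\bb$, so (2) has the following consequence. Let $n,n'$ both lie in $\cD'$, or both in $\cM^{op}$. Suppose that for some $y:\bb n\to\bb n'$, the morphisms $1_Y\otimes y$ commute with all $\pi(f)\otimes1$. Then $y$ defines a module natural transformation from $-\otimes n$ to $-\otimes n'$, and hence
\begin{equation}\label{commutant}
y=1_\bb\otimes\theta\quad\text{for some }\theta:n\to n'.
\end{equation}
We will also use the normalized partial trace $E_Y$ over a left tensor factor $Y$. It satisfies the Pimsner--Popa inequality $y\le\dim(Y)^2\,1_Y\otimes E_Y(y)$ for $y\ge0$.

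\begin{prop}\label{exist}
Every state in a gapped family has a realization.
\end{prop}

\begin{proof}
Let $\mathcal R$ be the weak closure of $A_{\ge1}$ in the GNS representation. We first find a minimal projection $e\in\mathcal R$ with $\omega(e)>0$. Let $s_n\in A_{[1,n]}\otimes A_{[1,n]}$ be the sum of the flips $\sum e_{ij}\otimes e_{ji}$ of the matrix blocks of $A_{[1,n]}$. By Lemma \ref{area}, $(\omega\otimes\omega)(s_n)=\Tr\rho_{[1,n]}^2\ge\lambda^2$. A weak limit point $s\in\mathcal R\bar\otimes\mathcal R$ satisfies
\[
s(a\otimes a')=(a'\otimes a)s,\qquad(\omega\otimes\omega)(s)\ge\lambda^2.
\]
For every finite partition of $1$ into central projections $z_i$ we get $s=s\sum z_i\otimes z_i$. Hence the diffuse part of the centre contributes nothing to $(\omega\otimes\omega)(s)$. So there is a minimal central projection $z$ with $\omega(z)>0$ and $s(z\otimes z)\ne0$. A multiple of this element is a unitary implementing the flip of $\mathcal Rz\bar\otimes\mathcal Rz$. A factor with inner flip is of type I \cite{Sa}, which gives $e$.

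Form the W*-category $\cA^{**}$, with the bidual morphism spaces, and complete it under subobjects. The action of $\cD$ extends normally. The projection $e$ lifts to a simple subobject $m$ of $1$. By the Pimsner--Popa inequality, each $\End(Ym)$ is finite dimensional. Thus the summands of the objects $Ym$ form an indecomposable, finitely semisimple module category $\cM$.

Let $z_Y\in\cA(Y,Y)^{**}$ be the central projection onto the span of the subobjects of $Y$ which are isomorphic to objects of $\cM$. Frobenius reciprocity gives $z_Y=1_Y\otimes z_1$. Let $\bb$ be the range of $z_1$, and let $\pi$ be compression by the $z_Y$. Conditions (1) and (2) hold, and it remains to prove $\omega(z_1)=1$.

There is a tautological identification
\begin{equation}\label{taut}
\cA(Y,Z)=\cA(YX^n,ZX^n),
\end{equation}
which makes $Y\mapsto YX^n$ a fully faithful module functor. It takes $\cM$ to a subcategory $\cM'$ of the same kind, and takes $z_1$ to the corresponding projection $z'_{X^n}=1_{X^n}\otimes z_1'$. Therefore $z_1\in A_{>n}^{**}$ for every $n$. Lemma \ref{cluster} gives $\omega(az_1)=\omega(a)\omega(z_1)$ for local $a$, so $\omega(z_1)=\omega(z_1)^2$. Since $\omega(z_1)\ge\omega(e)>0$, we are done.
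\end{proof}

\begin{lem}\label{unique}
Two realizations of a state have equivalent module categories. If both use $\cM$, then there are a unique $\gamma\in\Gamma$ and a unitary $u:\bb\gamma\to\bb'$, unique up to phase, with
\[
\pi'(f)=(1\otimes u)(\pi(f)\otimes1_\gamma)(1\otimes u^*),\qquad\rho'=u(\rho\otimes1_\gamma)u^*.
\]
For two continuous realizations, $\gamma_t$ is locally constant and $u_t$ can locally be chosen strongly continuous.
\end{lem}

\begin{proof}
Suppose $Y$ contains all simple objects. The normal extension of $\omega\circ E_Y$ to $\End(Y\bb)$ has support $1_Y\otimes\supp\rho$. This has central support $1$, because $\cM$ is indecomposable. So on $\cA(Y,Y)$, both $\pi$ and $\pi'$ are quasi-equivalent to the GNS representation of $\omega\circ E_Y$. Passing to corners, $\pi(f)\mapsto\pi'(f)$ extends to normal isomorphisms of all the morphism spaces, compatible with left tensoring. This is a module equivalence taking $\bb$ to $\bb'$. When $\cM'=\cM$ it is isomorphic to some $-\otimes\gamma$, which gives $u$. Uniqueness follows from \eqref{commutant}.

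Let $t_n\to t$. Pass to any subsequence on which $\gamma_{t_n}$ is constant and $u_{t_n}$ has a weak limit $u$. Then $u$ intertwines $\pi_t$ and $\pi'_t$, so by \eqref{commutant} it is a multiple of a unitary. Since the densities are compact and converge in norm,
\[
u_{t_n}(\rho_{t_n}^2\otimes1)=\rho'_{t_n}u_{t_n}(\rho_{t_n}\otimes1)\longrightarrow u(\rho_t^2\otimes1)
\]
in norm. Comparing norms shows that $u$ is unitary. Hence $\gamma_{t_n}=\gamma_t$ and $u_{t_n}\to u$ strongly along the subsequence. To fix the phase near a given point, require one nonzero matrix coefficient to be positive.
\end{proof}

We apply this to the shift. Composing $\pi$ with \eqref{taut} gives a functor $\pi^{(n)}$ with underlying object $X^n\bb$. Translation invariance and the Pimsner--Popa inequality give $\omega\le d^{2n}\,\omega\circ E_{X^n}$ on $\cA(X^n,X^n)=A_{\ge1}$. Thus $\pi^{(n)}$ is again a realization of $\omega$. For a continuous realization, the new densities are dominated by a trace norm continuous family. They are therefore locally precompact, and so continuous by uniqueness of the density.

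Lemma \ref{unique} now gives a unitary $X\bb\gamma\to\bb$. If $|\Gamma|$ divides $N$, iterating it gives a unitary
\[
U=U_N:X^N\bb\to\bb
\]
which intertwines $\pi^{(N)}$ and $\pi$. It is unique up to phase and locally strongly continuous in $t$, and we may take $U_{2N}=U(1\otimes U)$. For $f\in\Hom(YX^N,ZX^N)$ and $y\in\End(\bb)$ it satisfies
\begin{equation}\label{shift}
\pi(f)=(1\otimes U)(f\otimes1_\bb)(1\otimes U^*),\qquad\Tr\big(\rho\,U(1\otimes y)U^*\big)=\Tr(\rho y).
\end{equation}

\subsection{The \v Cech class}\label{sec:cech}

A \emph{cocycle} on an open cover $(O_i)$ of $T$ consists of locally constant $\gamma_{ij}\in\Gamma$ on double overlaps and continuous unitaries $\nu_{ijl}(t):\gamma_{ij}\gamma_{jl}\to\gamma_{il}$ on triple overlaps, which are associative on quadruple overlaps. Two cocycles are \emph{equivalent} if, on a common refinement, there are $g_i\in\Gamma$ and continuous unitaries $\gamma_{ij}g_j\to g_i\gamma'_{ij}$ intertwining $\nu$ and $\nu'$. The set of classes is $\check H^1(T,\cG_\cM)$. We refine covers freely, and in particular take them finite with all $\gamma_{ij}$ constant.

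The $\gamma_{ij}$ define a principal $\Gamma$-bundle. For fixed $\gamma_{ij}$, two choices of $\nu$ differ by a \v Cech 2-cocycle of continuous $U(1)$-valued functions, which has a class in $H^3(T,\Z)$. Since $\Gamma$-bundles and $H^3$ are homotopy invariant, so is $\check H^1(T,\cG_\cM)$.

\begin{defn}\label{invariant}
Let $\omega$ be a regular family. By Lemma \ref{unique} and connectedness of $T$, it has continuous realizations $(\cM,\bb_i,\pi_i,\rho_i)$ on an open cover, with a single $\cM$. After refinement, choose continuous intertwiners $u_{ij}:\bb_i\gamma_{ij}\to\bb_j$. By \eqref{commutant}, the equation
\begin{equation}\label{cocycle}
u_{jl}(u_{ij}\otimes1)=u_{il}(1\otimes\nu_{ijl})
\end{equation}
defines a cocycle. The \emph{invariant} of $\omega$ is $[\cM]$ together with the class of this cocycle.
\end{defn}

By Lemma \ref{unique} the class is independent of all choices. It is natural in $T$. It is unchanged by blocking, since $X$ and $X^N$ have the same half-chain category.

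\subsection{Families of valence bond states}

To represent every class, we must allow the bond object to jump. Without symmetry this is familiar from the Chern number pump \cite{S+}.

\begin{defn}
A \emph{twisted object} over a cocycle $(\gamma,\nu)$ consists of objects $\bb_i\in\Hilb(\cM)$, norm continuous families of compact positive $k_i(t)\in\End(\bb_i)$ on $O_i$, and unitaries $u_{ij}(t):(\supp k_i(t))\gamma_{ij}\to\supp k_j(t)$. We require that the $u_{ij}$ intertwine the $k_i$ and satisfy \eqref{cocycle}, and that $u_{ij}(k_i\otimes1)$ is norm continuous.
\end{defn}

For $s>0$, let $b_t^s\in\cM$ be the spectral subobject of $k_i(t)$ for $(s,\infty)$. A change of chart tensors it with an invertible object. So $\End(b_t^s)$ and $b_t^s\bar b_t^s\in\cD$ are independent of the chart, and we drop the index $i$. Near a point where $s$ is not in the spectrum of $k(t)$, the objects $b_t^s$ can be continuously identified with a fixed one. Continuity of morphisms always refers to these identifications.

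\begin{defn}
A \emph{valence bond family} consists of a twisted object, positive elements $r_t\in\End(b_t^2)$ with $\Tr r_t^2=1$, and isometries $W_t:b_t^1\bar b_t^1\to X$ defined up to phase. We require that $r_t$, and local representatives of $W_t$, are continuous on $b^s_t$ and $b^s_t\bar b^s_t$ for $1<s<2$.
\end{defn}

Fix a continuous $f:[0,\infty)\to[0,1]$ which is $0$ on $[0,3/2]$ and $1$ on $[2,\infty)$. Construction \ref{vb}, with $f(k(t))$ in \eqref{parent}, gives states $\varphi_t$ and operators $h_t$. They do not depend on charts or phases. They are continuous, since locally they can be computed on some $b^s$ with $1<s<3/2$. Thus $\varphi$ is a gapped family.

\begin{lem}\label{limit}
A valence bond family is regular, and its invariant is the class of its cocycle. Embedding preserves regularity and the invariant.
\end{lem}

\begin{proof}
Let $V_t:b\to Xb$ be isometries in $\Hilb(\cM)$ which extend to a strongly continuous family of unitaries $b\oplus b'\to Xb$. The inductive limit of the $X^nb$ along the maps $1\otimes V_t$ is then identified with the fixed object $\bb=b\oplus\bigoplus_{n\ge0}X^nb'$. Letting $f\in\Hom(YX^n,ZX^n)$ act as $f\otimes1$ defines strongly continuous functors $\pi_t$. They have weakly dense range provided two conditions hold. The projections onto the $X^nb$ should lie in the weak closure, and the corresponding corners of the weak closure should be all of $\Hom(YX^nb,ZX^nb)$.

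For a valence bond family, work locally with $b=b^s$ and the isometry $V$ of Construction \ref{vb}. The projection onto $X^nb$ is $\prod_{j>n}\pi(p_j)$. A morphism $y:YX^nb\to ZX^nb$ is implemented by $(1\otimes W)(y\otimes1_{\bar b})(1\otimes W^*)$. The density $r^2$ on $b\subset\bb$ gives the state $\varphi$.

For an embedding, first block so that a given continuous realization on $b$ has a shift unitary $U:Xb\to b$. Apply the construction to $V=(\iota\otimes1)U^*:b\to X'b$. The projection onto $X'^nb$ is the product of the projections $\iota\iota^*$ at all sites after $n$. Conjugating by $\iota$ at those sites, we see that the corner contains the image of $\cA(YX'^n,ZX'^n)$ under the old realization, which is dense. The old density on $b\subset\bb$ gives $\omega'$.

In both cases the given $u_{ij}$ intertwine the maps $V$ up to a phase. (In the first case $V$ has range in $Xb^2$, so the limit can be formed from $b^2$.) Correcting by powers of this phase, we extend the $u_{ij}$ to intertwiners of the limits. The extensions are continuous by Lemma \ref{unique}, because they are continuous after multiplication by the density. Restricting \eqref{cocycle} to the support of the density shows that $\nu$ is unchanged.
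\end{proof}

\begin{prop}\label{vbclass}
Every class in $\check H^1(T,\cG_\cM)$ is the invariant of a valence bond family. Two valence bond families with the same invariant are stably equivalent.
\end{prop}

\begin{proof}
First, every twisted object admits continuous isometries $W^0_t:b^1_t\bar b^1_t\to X_0$ into some site object, with no phase ambiguity. Choose a finite cover such that on $O_i$ some $b^{s_i}$ with $s_i<1$ is identified with a fixed object $b_i$. Let $(\chi_i)$ be a subordinate partition of unity. Take the direct sum of $\chi_i^{1/2}$ times the inclusions $b^1\bar b^1\subset b_i\bar b_i$, and enlarge the target to a site object.

Now take a cocycle on a cover with $n$ sets, a subordinate partition of unity $(\chi_l)$, and a simple $m\in\cM$. Put
\[
\bb_i=\bigoplus_{l:\,O_l\cap O_i\ne\emptyset}m\gamma_{li},\qquad k_i=\bigoplus_l3n\chi_l,\qquad u_{ij}(t)=\bigoplus_{l:\,\chi_l(t)>0}1_m\otimes\nu_{lij}(t).
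\]
Associativity of $\nu$ gives \eqref{cocycle}. Since $\|k(t)\|\ge3$, we can let $r_t$ be the normalization of $(k(t)-2)_+$. Together with $W^0$ this is a valence bond family, and Lemma \ref{limit} computes its invariant.

Next suppose $(\bb,k,r,W)$ and $(\bb',k',r',W')$ have the same invariant. After refining, tensoring the $\bb_i'$ with invertible objects, and adjusting the $u'_{ij}$, we may assume that the cocycles are equal. The representatives of $W_t$ span a line bundle over $T$. Embed its dual in some $T\times\mathbb C^q$, and tensor $W_t$ with the dual unit vector. This changes the states by an embedding $X\to X\otimes\mathbb C^q$ and removes the phase ambiguity. Do the same for $W'$.

On the twisted object $(\bb\oplus\bb',k\oplus k')$, define an isometry into $X\oplus X'\oplus X_0$. Use $W$ on $b^1\bar b^1$, use $W'$ on the corresponding primed summand, and use the isometry $W^0$ of the direct sum on the two mixed summands. Then $\cos\theta\,r_t\oplus\sin\theta\,r'_t$, for $0\le\theta\le\pi/2$, defines a valence bond family over $T\times[0,\pi/2]$. Its ends are embeddings of the two given families.
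\end{proof}

\section{Classification of gapped families}

\subsection{Approximation by valence bond families}

\begin{prop}\label{approx}
Let $\omega$ be a regular family and $0<\epsilon<1$. For every sufficiently large multiple $N$ of $|\Gamma|$, there is a valence bond family with site object $X^N$ such that $\omega_t(h_t)\le\epsilon$ for all $t$.
\end{prop}

\begin{proof}
For a constant $M>0$, the realizations in Definition \ref{invariant} give a twisted object with $k=M\rho$. Let $g:[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$, and put $G=g(k)$. For a morphism $y$ with source $\bb$, write $\|y\|_\rho=\Tr(\rho y^*y)^{1/2}$. By trace norm continuity and compactness of $T$, we can fix $M$ so that $\|1-G\|_\rho\le\sqrt\epsilon/4$ for all $t$. Let $r$ be the normalization of $G\rho^{1/2}$.

\emph{Step 1: an approximate isometry.} Let $b=b^s_t$ with $s>0$, and let $v:b\to\bb$ be the inclusion. Since $\rho$ is invertible on $b$, the morphism $R=|v^*\rho^{1/2}v\rangle$ is a duality. So there is a unique $\widetilde W:b\bar b\to X^N$ with
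\begin{equation}\label{mate}
(1\otimes v^*)U_N^*v=(\widetilde W\otimes1_b)(1_b\otimes R).
\end{equation}
These maps are compatible with changing $s$. Up to phase, they are independent of the chart and continuous in $t$. We claim that $\widetilde W^*\widetilde W\to1$ on $b^{1/2}\bar b^{1/2}$ as $N\to\infty$, uniformly in $t$.

It suffices to consider sequences $N\to\infty$ and $t_N\to t$, and we may pass to subsequences. Choose $s<1/2$ outside the spectrum of $k(t)$, and identify the objects $b^s_{t_N}$ with $b=b^s_t$. For $n\in\cM^{op}$ or $n=1_{\cD'}$, and $y\in\End(\bb n)$, put
\[
\mathbb E_N(y)=(U_N\otimes1_n)(1_{X^N}\otimes y)(U_N^*\otimes1_n),
\]
with $U_N$ taken at $t_N$. By \eqref{shift}, this commutes with $\pi_{t_N}(f)\otimes1$ for any fixed local $f$ once $N$ is large. Hence for bounded $y_N$, every weak limit point of $\mathbb E_N(y_N)$ has the form $1_\bb\otimes\theta$, by \eqref{commutant}. When $n=1$, the scalar $\theta$ is the corresponding limit of $\Tr(\rho_{t_N}y_N)$, by the second identity in \eqref{shift}.

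Let $\bar R$ solve the conjugate equations with $R$. Solving \eqref{mate} for $\widetilde W$ gives
\[
\widetilde W^*\widetilde W=(v^*\otimes1)\,\mathbb E_N\big((v\otimes1)\bar R\bar R^*(v^*\otimes1)\big)\,(v\otimes1).
\]
So we may assume $\widetilde W^*\widetilde W\to1_b\otimes\theta$ with $\theta\in\End(\bar b)$. For $y\in\End(b)$, equation \eqref{mate} also gives
\[
(1\otimes R^*)(\widetilde W^*\widetilde W\otimes y)(1\otimes R)=v^*\mathbb E_N(vyv^*)v.
\]
In the limit, $R^*(\theta\otimes y)R=\Tr(\rho\,vyv^*)=R^*(1\otimes y)R$. Since $R$ is a duality, $\theta=1$. This proves the claim.

\emph{Step 2: an exact isometry.} We correct $\widetilde W$ in a way that stays continuous where the bond object jumps. Put $s_n=1-2^{-n-1}$. Choose continuous $f_n:[0,\infty)\to[0,1]$, equal to $0$ on $[0,s_n]$ and to $1$ on $[s_{n+1},\infty)$, and put $\Phi_n=f_n(k)\otimes\overline{f_n(k)}$. Define
\[
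W_0=\widetilde W,\qquad W_{n+1}=W_n\big(1-\tfrac12\Phi_n(W_n^*W_n-1)\Phi_n\big).
\]
Let $e_n$ be the norm of the compression of $W_n^*W_n-1$ to $b^{s_n}\bar b^{s_n}$. In $e_{n+1}$ the first order terms cancel, so $e_{n+1}\le2e_n^2$ when $e_n\le1$. For large $N$ the $W_n$ therefore converge uniformly in $t$. The limit $W$ is isometric on $b^1\bar b^1$, and $\sup_t\|W-\widetilde W\|\to0$ as $N\to\infty$. Thus $r$ and $W$ define a valence bond family.

\emph{Step 3: the energy.} By \eqref{shift}, $\omega(h)^{1/2}=\|(h^{1/2}\otimes1)(1\otimes U^*)U^*\|_\rho$. Insert three cutoffs to obtain
\[
Q=(1\otimes1\otimes G)(1\otimes U^*)(1\otimes G)U^*G.
\]
Inserting them from left to right, and using the second identity in \eqref{shift}, shows that
\[
\|Q-(1\otimes U^*)U^*\|_\rho\le3\|1-G\|_\rho.
\]
By \eqref{mate},
\[
Q=(\widetilde W\otimes\widetilde W\otimes1)\big(G\otimes|G\rho^{1/2}\rangle\otimes|G\rho^{1/2}\rangle\big).
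\]
If $\widetilde W$ is replaced by $W$, this is annihilated by $h\otimes1$. So $\omega(h)^{1/2}\le\frac34\sqrt\epsilon+o(1)$, uniformly in $t$.
\end{proof}

\subsection{Proof of the classification}

We use Proposition \ref{approx} twice: at a single point to prove regularity, and then over all of $T$. Fix $0<\epsilon<1$ with $2e^{12}\sqrt{2\epsilon}\le\epsilon_*/2$.

\begin{prop}\label{regular}
Every gapped family is regular.
\end{prop}

\begin{proof}
Fix $t_0$. By Proposition \ref{exist}, $\omega_{t_0}$ is a regular family over a point. Apply Proposition \ref{approx} to it, with $N$ so large that also $\kappa_N\le\epsilon_*/2$ in Lemma \ref{correct} for the whole family. We obtain one valence bond state $\varphi$ on the blocked chain, with $\omega_t(h)\le2\epsilon$ for $t$ near $t_0$. Lemma \ref{correct} gives a continuous family $\tilde h_t\ge0$ with $\omega_t(\tilde h_t)=0$ and $\|\tilde h_t-h\|_2\le\epsilon_*$. The state $\omega_t$ minimizes the expectation of $\tilde h_t$. So by Proposition \ref{kam},
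\[
\omega_t(a)=\varphi(w_t\beta_t^+(a)w_t^*)\qquad(a\in A_{\ge1}).
\]
Let $\pi$ be a realization of $\varphi$. For local $w$, the functional $\varphi(w\cdot w^*)$ on $A_{\ge1}$ is $\pi$-normal, because $\varphi$ is normal for every $\pi^{(n)}$. By approximation the same holds for every $w\in A$, and the density is trace norm continuous in $w$. Hence $\pi_t=\pi\circ\beta_t^+$ is a continuous realization near $t_0$.
\end{proof}

\begin{prop}\label{deform}
After blocking, every gapped family is homotopic to a valence bond family.
\end{prop}

\begin{proof}
By Propositions \ref{regular} and \ref{approx}, there are $N$ with $\kappa_N\le\epsilon_*/2$ and a valence bond family $\varphi$ on $X^N$ with $\omega_t(h_t)\le\epsilon$. Take $\tilde h_t$ from Lemma \ref{correct}, and put
\[
x_{t,\theta}=(1-\theta)h_t+\theta\tilde h_t,\qquad(t,\theta)\in T\times[0,1].
\]
Apply Proposition \ref{kam}(1) at each point separately. It gives a unique minimizing invariant state $\psi_{t,\theta}$, which has gap $1/2$. A weak* limit of minimizers is a minimizer, so uniqueness implies that $\psi_{t,\theta}$ is weak* continuous. This is a gapped family with $\psi_{t,0}=\varphi_t$ and $\psi_{t,1}=\omega_t$.
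\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{regular}, the invariant is defined for all gapped families. Applying that proposition over $T\times[0,1]$ shows that homotopic families have the same invariant. It is unchanged by blocking, and by embedding (Lemma \ref{limit}). So it descends to stable equivalence classes. The resulting map is surjective by Proposition \ref{vbclass}, and injective by Propositions \ref{deform} and \ref{vbclass}.
\end{proof}

\subsection{Pumps and obstructions}\label{sec:examples}

The associator of the invertible objects of $\cD'$ defines a class $o_\cM\in H^3(\Gamma_\cM,U(1))\cong H^4(B\Gamma_\cM,\Z)$. We call the $\Gamma_\cM$-bundle underlying the invariant of a family its \emph{monodromy}.

\begin{cor}\label{pumps}
Fix an indecomposable module category $\cM$, and consider gapped families in the phase $\cM$ up to stable equivalence.
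\begin{enumerate}
\item Families over $S^1$ are classified by conjugacy classes in $\Gamma_\cM$.
\item If $T$ is simply connected, families over $T$ are classified by $H^3(T,\Z)$.
\item A bundle with classifying map $q:T\to B\Gamma_\cM$ is a monodromy if and only if $q^*o_\cM=0$ in $H^4(T,\Z)$. In that case $H^3(T,\Z)$ acts transitively on the classes of families with this monodromy.
\end{enumerate}
\end{cor}

\begin{proof}
Given transition functions $\gamma_{ij}$, choose arbitrary continuous unitaries $\nu_{ijl}$. Their failure to be associative is a \v Cech 3-cocycle of continuous $U(1)$-valued functions, with class $\pm q^*o_\cM$. Together with Section \ref{sec:cech} and Theorem \ref{main}, this gives (3), and (1) is a special case. For (2) we may take all $\gamma_{ij}=1$. An equivalence between two such cocycles has constant $g_i$, so it changes $\nu$ by a coboundary.
\end{proof}

For an on-site symmetry $G$ and the phase of a product state, we have $\cM=\cD=\Rep(G)$. Then $\Gamma_\cM=\Hom(G,U(1))$ and $o_\cM=0$, so families are classified by $H^1(T,\Hom(G,U(1)))\times H^3(T,\Z)$. For the Fibonacci category there is a single module category and $\Gamma_\cM$ is trivial. Gapped families of Fibonacci anyon chains are therefore classified by $H^3(T,\Z)$.

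Taking $\cM=\cD=\Hilb(G,\kappa)$ shows that every finite group and every class in $H^4(BG,\Z)$ occur as a pair $(\Gamma_\cM,o_\cM)$. For instance, let $G=\Z/2$ with $\kappa$ nontrivial. Then $o_\cM$ generates $H^4(\mathbb{RP}^\infty,\Z)$, and its restriction to $\mathbb{RP}^4$ is nonzero. Up to stable equivalence, the nontrivial pump over $\mathbb{RP}^1$ therefore extends to a gapped family over $\mathbb{RP}^3$, but to no gapped family over $\mathbb{RP}^4$.

\end{document}
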